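\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\bs}{\bar\sigma}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Domain growth in $d=1$]{Domain growth at positive temperature\\ in the $d=1$ Ising model with inverse square interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Glauber dynamics of the Ising chain with ferromagnetic couplings $|x-y|^{-2}$, at any temperature below the critical one. For every translation invariant initial law the excess free energy at time $t$ is at most $t^{-1/2+o(1)}$, and the domains have size at least $t^{1/2-o(1)}$. We also prove that the exponent $1/2$, which is the one predicted by Bray and Rutenberg, cannot be improved for any ergodic and spin flip symmetric initial law.

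\medskip\noindent Key words: Coarsening, Glauber dynamics, Long range interactions, Entropy production, Peierls estimates
\end{abstract}
\maketitle

\section{Introduction}

To derive the law of domain growth from a microscopic dynamics is an old problem of non-equilibrium statistical mechanics. A ferromagnet quenched below its critical temperature breaks into domains of the two phases. According to Lifshitz, \cite{Lif}, and Allen and Cahn, \cite{AC}, their size grows as $t^{1/2}$ when the magnetization is not conserved; see \cite{Bray} for a review. The law can be checked in the nearest neighbor chain solved by Glauber, \cite{Gl}, but that chain orders only at zero temperature. At a positive temperature the walls move through a fluctuating medium, new droplets keep appearing, and no exact solution is available.

The rigorous results are of a different kind. Holley, \cite{Ho}, proved that the free energy decreases along the Glauber dynamics, with no rate. Kohn and Otto, \cite{KO}, found a method to bound the speed of coarsening from above in deterministic gradient flows; it does not show that coarsening takes place. For the planar Ising model, Gheissari and Sly, \cite{GS}, proved rapid ordering from strongly biased initial data, and Ganguly and Gheissari, \cite{GG}, polynomial mixing with plus boundary conditions. In both cases one phase dominates from the start. To our knowledge the growth exponent after a symmetric quench has not been determined in any Ising model on $\mathbb Z^d$ at a temperature $0<T<T_c$.

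In one dimension an ordered phase requires long range forces. For couplings $|x-y|^{-1-s}$, $0<s\le1$, the predicted size of the domains is $t^{1/(1+s)}$, see Bray and Rutenberg, \cite{BR,RB}, and also \cite{LC,CLP}. The prediction rests on scaling assumptions, on effective equations for the walls and on simulations. The equilibrium theory of the case $s=1$ is well developed. Fr\"ohlich and Spencer, \cite{FS}, proved that there is a phase transition, and Aizenman, Chayes, Chayes and Newman, \cite{ACCN}, that the magnetization jumps at $T_c$; see also \cite{IN,DGT,Bh}.

In this paper we determine the exponent for $s=1$, at all temperatures below $T_c$. The energy is
\begin{equation}\label{ham}
H(\si)=-\sum_{i<j}\frac{\si_i\si_j}{(j-i)^2},\qquad \si\in\{-1,1\}^{\mathbb Z},
\end{equation}
and the spins evolve by the heat bath dynamics. We prove that the excess free energy per site is at most $t^{-1/2+o(1)}$ at all large times, whatever the translation invariant initial law. As a consequence, an interval of length $t^{1/2-\ka}$, $0<\ka<1/2$, has with high probability the magnetization of a pure phase. In the opposite direction, the free energy of the slowest initial law is $t^{-1/2+o(1)}$ at all large times, and each ergodic symmetric law attains the exponent $1/2$ along a sequence of times. We do not obtain the latter bound at all times for a fixed law, and we do not treat $T=T_c$ or $s<1$.

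The main step is an inequality between the free energy $h$ and the entropy production $D$, namely $h\le D^{1/3-o(1)}$. To see where the power comes from, suppose that the walls are at distance $L$ from each other, so that $h\approx L^{-1}$. Flipping the spins between two of them gains an energy logarithmic in $L$, which is the basis of the Peierls estimates in \cite{FS} and \cite{CFMP}. If we flip these spins one at a time, starting from a wall, the wall just moves and meets no energy barrier. A path of $L$ steps without barriers is covered in a time $L^2$, hence $D\gtrsim L^{-3}$. The difficulty is that any error of order $\log L$ in the energy along the path would change the exponent. We must therefore compute the energies with the true magnetization of the medium, and for this the medium must be in local equilibrium. We prove the two facts together, by induction on the length scale.

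In Section \ref{s2} we state the results and define the distance from local equilibrium. In Section \ref{s3} we define walls and prove the Peierls estimates. In Section \ref{s4} we carry out the induction and deduce the decay of the free energy. In Section \ref{s5} we show that the exponent is optimal. The entropy balance and the equilibrium estimates are proved in the appendices.

\section{Free energy and entropy production}\label{s2}

Intervals are intervals of $\mathbb Z$. We denote by $\ga_\La(\cdot|\xi)$ the Gibbs measure in $\La$ at inverse temperature $\beta$ with boundary condition $\xi$, and by $\mu_\La$ the one with free boundary conditions. We fix $\beta>\beta_c$ and call $m>0$ the spontaneous magnetization. The spin at $x$ flips at rate $c_x(\si)=\ga_{\{x\}}(-\si_x|\si)$, and $\nu_t$ is the law at time $t$, see \cite{Li}. We write $\nabla_xg(\si)=g(\si^x)-g(\si)$, where $\si^x$ is $\si$ flipped at $x$.

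Unless otherwise stated, $c,C$ are positive constants which depend only on $\beta$. The constants in $O(\cdot)$ may also depend on auxiliary parameters such as $\ka,\ep,\eta,A$. None of them depends on the measure, the configuration, the time or the length scale.

\subsection{Main results}
For a translation invariant law $\nu$ with marginals $\nu_\La$, the excess free energy is the specific relative entropy
\[
h(\nu)=\lim_{|\La|\to\infty}|\La|^{-1}\Ent(\nu_\La|\mu_\La).
\]
Let $\bs(I)$ be the mean of the spins in $I$. We call $I$ \emph{$\ep$-pure} if $\big||\bs(I)|-m\big|\le\ep$.

\begin{thm}\label{main}
Let $\beta>\beta_c$ and $\ka>0$. For all translation invariant $\nu_0$ and all $t\ge1$,
\begin{equation}\label{decay}
h(\nu_t)\le O(1)\,t^{-1/2+\ka}.
\end{equation}
Moreover, for any $\ep>0$ there is $a>0$ such that for all intervals $I$
\begin{equation}\label{growth}
\nu_t(I\text{ is not $\ep$-pure})\le O(1)\big(|I|\,t^{-1/2+\ka}+|I|^{-a}\big).
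\end{equation}
\end{thm}

\begin{thm}\label{sharp}
Let $\beta>\beta_c$.

(i) If $\nu_0$ is ergodic and invariant under the global spin flip, for instance if the initial spins are independent and symmetric, then
\[
\limsup_{t\to\infty}\frac{\log h(\nu_t)}{\log t}=-\frac12 .
\]

(ii) As $t\to\infty$, $\ \sup_{\nu_0}h(\nu_t)=t^{-1/2+o(1)}$, the supremum being over translation invariant laws.
\end{thm}

\subsection{Equilibrium estimates}
By \cite{ACCN}, $m(\beta')>0$ implies $2\beta' m(\beta')^2\ge1$. Taking $\beta_c<\beta'<\beta$ we get
\begin{equation}\label{theta}
\theta:=2\beta m^2>1 .
\end{equation}
The couplings between an interval $\La$ and its complement add up to at most $2\log|\La|+C$, so that
\begin{equation}\label{rn}
C^{-1}|\La|^{-4\beta}\le\ga_\La(\si|\xi)/\mu_\La(\si)\le C|\La|^{4\beta}.
\end{equation}
The following estimate is proved in Appendices \ref{aB} and \ref{aC}.

\begin{prop}\label{eq}
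For any $\ep>0$ there are $a>0$ and $n_0$ such that, for any interval $\La$ and any disjoint intervals $I_1,\dots,I_k\subset\La$ of length at least $n_0$,
\[
\mu_\La(\text{no $I_j$ is $\ep$-pure})\le\prod_j|I_j|^{-a}.
\]
\end{prop}

If $\La$ consists of $k$ translates of $I$ and $X$ counts those which are not pure, it follows that $\mu_\La[e^X]\le(1+2|I|^{-a})^k$. Since $\nu[X]\le\Ent(\nu_\La|\mu_\La)+\log\mu_\La[e^X]$, for translation invariant $\nu$ and $|I|\ge n_0$ we obtain
\begin{equation}\label{pure}
\nu(I\text{ is not $\ep$-pure})\le|I|\,h(\nu)+2|I|^{-a}.
\end{equation}
Thus \eqref{growth} follows from \eqref{decay}.

\subsection{Distance from local equilibrium}
Let $\nu$ be translation invariant. Given the spins $\xi$ outside an interval $\La$, let $f$ be the density of $\nu(\cdot|\xi)$ with respect to $\ga_\La(\cdot|\xi)$ and let $g=\sqrt f$. Call $V_\La(\xi)\in[0,1]$ the variance of $g$ under $\ga_\La(\cdot|\xi)$. We define
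\[
\delta(R)=\nu[V_\La]\quad\text{for }|\La|=\lfloor R\rfloor,\qquad D=D(\nu)=\delta(1).
\]
For $B\subset\La$ the conditional density in $B$ is $f/\ga_Bf$. Hence
\begin{equation}\label{cons}
\nu[V_B|\xi]=\ga_\La\big[(g-\ga_Bg)^2\big|\xi\big]\le V_\La(\xi).
\end{equation}
In particular $\delta$ is nondecreasing and, the single site probabilities being bounded below,
\begin{equation}\label{dir}
\nu[\cE]\le C|\La|D,\qquad \cE=\cE(\xi):=\sum_{x\in\La}\ga_\La\big[(\nabla_xg)^2\big|\xi\big].
\end{equation}
Finally $\ga_\La g\le1$, so $f\le2+2(g-\ga_\La g)^2$, and for any event $E$
\begin{equation}\label{transfer}
\nu(E)\le2\sup_\xi\ga_\La(E|\xi)+2\delta(|\La|).
\end{equation}

The next lemma is a version of Holley's computation, \cite{Ho}. It is proved in Appendix \ref{aA}.

\begin{lemma}\label{bal}
Let $\nu_0$ be any law and $|\La|\ge2$. Let $f_t$ be the density of $(\nu_t)_\La$ with respect to $\mu_\La$, $S_t=\mu_\La[f_t\log f_t]$ and $\mathcal D_t=\sum_{x\in\La}\mu_\La[(\nabla_x\sqrt{f_t})^2]$. For $t>0$ and any function $G$ of the spins in $\La$,
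\begin{align}
\frac{dS_t}{dt}&\le-c\,\mathcal D_t+C\log|\La|,\label{bal1}\\
\Big|\frac d{dt}\nu_t[G]\Big|&\le C\,\mathcal D_t^{1/2}\Big(\sum_x\nu_t[(\nabla_xG)^2]\Big)^{1/2}+C\max_x\|\nabla_xG\|_\infty\log|\La|.\label{bal2}
\end{align}
If $\nu_0$ is translation invariant, then for $s<t$
\begin{equation}\label{diss}
h(\nu_t)+c\int_s^tD(\nu_u)\,du\le h(\nu_s).
\end{equation}
\end{lemma}

\section{Walls and Peierls estimates}\label{s3}

In this section we consider two configurations in an interval of length about $R$, and we transform them by single spin flips into two configurations with the same pattern of phases. In Subsection \ref{ss31} we express the energy in terms of local magnetizations, and in Subsection \ref{ss32} we single out the configurations where these are under control. Walls are erased in pairs in Subsection \ref{ss33}. The wall which may be left is dealt with in Subsection \ref{ss34}.

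\subsection{Energy of an interval}\label{ss31}
For any sequence $\si$ with values in $[-2,2]$ let
\[
m_x^-(u)=\bs((x-u,x]),\qquad m_x^+(u)=\bs((x,x+u]),\qquad W_x^\ell=\sum_{i,j=1}^\ell\frac{\si_{x+1-i}\,\si_{x+j}}{(i+j-1)^2}.
\]
Flipping the spins in $(x,y]$ changes the energy by
\begin{equation}\label{flip}
\Delta H=2W_x^{y-x}+2W_y^{y-x}+O(1).
\end{equation}

\begin{lemma}\label{parts}
Let $k(u,v)=6uv/(u+v)^4$. Then
\[
W_x^\ell=\sum_{u,v\le\ell}k(u,v)\,m_x^-(u)\,m_x^+(v)+O(1).
\]
Moreover $\sum_vk(u,v)\le C/u$, $\ \sum_{u\le\ell<v}k(u,v)\le C$ and $\ \sum_{u,v\le\ell}k(u,v)=\log\ell+O(1)$.
\end{lemma}

\begin{proof}
We sum by parts in $i$ and $j$. The mixed second difference of $(u+v-1)^{-2}$ is $6(u+v)^{-4}+O((u+v)^{-5})$. The error terms are bounded by multiples of $\sum uv(u+v)^{-5}$ and of $\sum_{u\vee v>\ell}(u\wedge\ell)(v\wedge\ell)(u+v)^{-4}$, and both sums are $O(1)$. The properties of $k$ follow from $k\le6u/v^3$ and from $\sum_vk(u,v)=u^{-1}+O(u^{-2})$, which holds because $\int_0^\infty6s(1+s)^{-4}ds=1$.
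\end{proof}

\subsection{Regular configurations}\label{ss32}
Let $\eta>0$ be small, depending on $\beta$, and let $A\ge1$. We set $\ep=\eta^2$ and fix an integer $M>A/(\theta-1)$, then a large integer $N\ge10M/\ep$. The integer $R$ is large depending on all of these, and
\[
\rho=\lceil R^\ep\rceil,\qquad b=\lfloor R^{1-\eta}/\log R\rfloor,\qquad w=2Nb,\qquad n=R/b.
\]
A site $x$ is \emph{left good} with sign $s=\pm1$ if $|m_x^-(u)-sm|\le\ep$ for all $\rho\le u\le b$. \emph{Right good} sites are defined in the same way with $m_x^+$. A site is \emph{good} if it is both left and right good with the same sign, which is then denoted by $s(x)$.

Let $\La=(l,r]$ with $R\le|\La|\le2R$. A configuration in $\La$ is \emph{regular} if it has the following two properties.

\smallskip
{\bf R.1} For all $x\in[l,r]$ and both signs, $\sum_uu^{-1}\big||m_x^\pm(u)|-m\big|\le5\ep\log R$. The sum is over those $u\le b$ for which the interval defining $m_x^\pm(u)$ lies in $\La$.

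\smallskip
{\bf R.2} Any interval of $w$ sites of $\La$, at distance more than $b$ from $\La^c$, contains at most $\ep w$ sites which are not good.

\begin{lemma}\label{reg}
The probability that the configuration in $\La$ is not regular is at most $R^{-A}$ under any $\ga_\La(\cdot|\xi)$, and at most $n\,\delta(R^{1-\eta})+R^{-A}$ under $\nu$.
\end{lemma}

\begin{proof}
Here pure means $\ep/2$-pure. Each single condition in R.1 and R.2 involves an interval of length at most $2w$. We show that it fails with probability at most $R^{-A-3}$ under any Gibbs measure $\ga_B(\cdot|\xi)$, where $B$ is an interval of length at most $2R$ which contains the spins involved. The first claim then follows by a union bound. For the second we cover $\La$ by at most $n/2$ intervals of length $4w$, overlapping by half, and use \eqref{transfer} in each.

Let $\mathcal U$ be the set of the integers $\lceil\rho(1+\ep/8)^i\rceil\le b$, $i\ge0$, so that $|\mathcal U|=O(\log R)$. If $\rho\le u\le b$ and $u'$ is the largest element of $\mathcal U$ not exceeding $u$, then $|m_x^\pm(u)-m_x^\pm(u')|\le\ep/2$.

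For R.1, say with the plus sign, consider the intervals $(x+\lfloor\ep u'\rfloor,x+u']\subset\La$, $u'\in\mathcal U$. By Proposition \ref{eq} and \eqref{rn}, the probability that $j$ of them are disjoint and not pure is at most $CR^{4\beta}(|\mathcal U|(\rho/2)^{-a})^j$. This is less than $R^{-A-3}$ for a suitable $j=O(1)$. Each interval meets $O(1)$ others, so outside this event only $O(1)$ of them are not pure. The corresponding values of $u$ contribute $O(1)$ to the sum in R.1. The other $u\ge\rho$ contribute at most $3\ep\log R$, and the $u<\rho$ at most $\ep\log R+O(1)$.

If $x$ is not good, one of the intervals $(x,x+u']$, $(x-u',x]$, $u'\in\mathcal U$, and $(x-\rho,x+\rho]$ is not pure. They all lie in $(x-b,x+b]$. Therefore, for $N$ large,
\begin{equation}\label{grid}
\text{Prob}\big(\text{more than $\ep N$ of the sites $x+2ib$, $1\le i\le N$, are not good}\big)\le R^{-A-4},
\end{equation}
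because the left side is at most $CR^{4\beta}2^N(3|\mathcal U|\rho^{-a})^{\ep N}$. An interval of $w$ sites is a union of $2b$ such progressions, which proves the bound for R.2.
\end{proof}

We call the boundary condition $\xi$ \emph{good} if $l$ is left good and $r$ is right good; the two signs are denoted by $s_l,s_r$. In the rest of this section $\xi$ is good and $\ga=\ga_\La(\cdot|\xi)$. A configuration is \emph{nearly regular} if it is obtained from a regular one by flipping at most $M$ subintervals of $\La$. For such a configuration, for all $x\in[l,r]$ and all intervals $I\subset\La$,
\begin{gather}
\sum_{u\le b}u^{-1}\big||m_x^\pm(u)|-m\big|\le C\ep\log R,\label{r1}\\
\#\{y\in I\text{ not good}\}+\Big|\sum_{y\in I}\si_y-m\sum_{y\in I\text{ good}}s(y)\Big|\le C\ep(|I|+w).\label{r2}
\end{gather}
To prove \eqref{r1}, say for $m_x^-$, let $d=x-l$. If $u\ge(d+\rho)/\ep$ then $|m_x^-(u)-s_lm|\le3\ep$, and the terms with $d<u<(d+\rho)/\ep$ add up to at most $\log\rho+O(1)$. This and R.1 settle the regular case. The flip of an interval is the product of two flips of half lines. The flip of a half line which starts at distance $e$ from $x$ changes $|m_x^\pm(u)|$ only for $u>e$, by at most $2e/u$, so it changes the sum by at most $2$.

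For \eqref{r2}, observe that a flip does not affect whether a site is good, unless the site is within distance $b$ of an endpoint of the flipped interval. The first term is thus bounded by R.2 and the choice of $N$. The second is then bounded because $\sum_{y\in I}m_y^+(b)$ differs from $\sum_{y\in I}\si_y$ by at most $2b$.

\subsection{Erasing domains}\label{ss33}
Let $S$ be defined by $S(x)-S(x-1)=\si_x$. A point $x\in[l,r]$ is a \emph{wall} if either $S(y)\le S(x)+\rho$ for all $|y-x|\le b$, or $S(y)\ge S(x)-\rho$ for all $|y-x|\le b$.

\begin{lemma}\label{wall}
Let the configuration be nearly regular.

(i) For $\ell\le b$ and $x\in[l,r]$ we have $W_x^\ell\le m^2\log\ell+C\ep\log R$. If $x$ is a wall, then
\[
W_x^\ell\le-m^2\log\ell+C\ep\log R.
\]
Both bounds hold for $\ell\le2R$ with $\ep$ replaced by $\eta$.

(ii) If $l\le x\le y\le r$, $x$ is left good, $y$ is right good and their signs are opposite, then $[x,y]$ contains a wall.
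\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{parts} and \eqref{r1}. At a wall, say of the first type, $m_x^-(u)\ge-\rho/u$ and $m_x^+(u)\le\rho/u$. Hence
\[
|m_x^\pm(u)\pm m|\le\big||m_x^\pm(u)|-m\big|+2\min(1,\rho/u),
\]
and the second bound follows in the same way. The extension to $\ell\le2R$ holds because $\log(2R/b)\le2\eta\log R$. In (ii), if $x$ has sign $+$, a point where $S$ attains its maximum over $[x,y]$ is a wall. If $x$ has sign $-$ we take the minimum.
\end{proof}

Starting from a regular $\si$ we repeat the following operation, called an \emph{erasure}. If the leftmost and the rightmost wall are at distance more than $b$, we flip the spins between them, one at a time from left to right. We stop when this is no longer possible or when $M$ erasures have been made, and we call $\si^*$ the final configuration. We say that $\si$ is \emph{tame} if it is regular and fewer than $M$ erasures are made.

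\begin{prop}[Peierls estimates]\label{peierls}
The image under $\si\mapsto\si^*$ of the restriction of $\ga$ to regular configurations is at most $2\ga$. Moreover
\begin{align}
\ga\big[(g(\si)-g(\si^*))^2;\ \si\text{ regular}\big]&\le R^{2+C\eta}\cE,\label{p1}\\
\ga\big[1+f;\ \si\text{ regular, not tame}\big]&\le3R^{-A}+R^{2+C\eta}\cE.\label{p2}
\end{align}
\end{prop}

\begin{proof}
By \eqref{flip}, Lemma \ref{wall} and \eqref{theta}, in an erasure
\[
\beta\Delta H\le-2\theta\log b+C\eta\log R\le-(1+\theta)\log R,
\]
if $\eta$ is small. There are at most $9R^2$ choices for the flipped interval. Thus, for any configuration $\zeta$ and $j\le M$,
\begin{equation}\label{count}
\ga(\si\text{ is regular and becomes $\zeta$ after $j$ erasures})\le(9R^{1-\theta})^j\ga(\zeta).
\end{equation}
The sum over $j$ is at most $2\ga(\zeta)$, which proves the first claim.

The path from $\si$ to $\si^*$ has at most $2MR$ steps. So $(g(\si)-g(\si^*))^2$ is at most $2MR$ times the sum of $(\nabla_xg(\zeta))^2$ over its steps $\zeta\to\zeta^x$. We bound the total weight of the $\si$ whose path contains a given step. There are at most $3R$ choices for the wall $y$ from which the current erasure started. The choice determines the configuration $\zeta'$ at the beginning of that erasure, since $\zeta$ is $\zeta'$ flipped in $(y,x-1]$. As $y$ is a wall of $\zeta'$, the two logarithms given by \eqref{flip} and Lemma \ref{wall} cancel, and
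\begin{equation}\label{barrier}
\ga(\zeta')\le R^{C\eta}\ga(\zeta).
\end{equation}
By \eqref{count} the total weight is at most $6R^{1+C\eta}\ga(\zeta)$, which proves \eqref{p1}.

Finally we write $f(\si)\le2f(\si^*)+2(g(\si)-g(\si^*))^2$. Then \eqref{p2} follows from \eqref{p1} and from \eqref{count} with $j=M$, because $(9R^{1-\theta})^M\le R^{-A}$ and $\ga[f]=1$.
\end{proof}

\subsection{Moving the last wall}\label{ss34}
Two nearly regular configurations are \emph{matched} if at most $4w$ sites of $\La$ are good in both, with opposite signs.

\begin{prop}\label{match}
There is a random map $(\si,\tau)\mapsto(\hat\si,\hat\tau)$ from pairs of tame configurations to matched pairs with the following properties. Let $\mathbb E$ denote the integral over the map and over $\ga\otimes\ga$ restricted to tame pairs. Then the image measure is at most $nR^{C\ep}\,\ga\otimes\ga$, and
\begin{equation}\label{m1}
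\mathbb E\big[(g(\si)-g(\hat\si))^2+(g(\tau)-g(\hat\tau))^2\big]\le R^{2+C\eta}\cE.
\end{equation}
\end{prop}

\begin{proof}
Let $z$ be the leftmost wall of $\si^*$, with $z=l$ if there is none. All the walls of $\si^*$ are in $[z,z+b]$. By Lemma \ref{wall}(ii) the good sites of $\La$ have sign $s_l$ to the left of $z$, and sign $s_r$ to the right of $z+b$. Define $z'$ in the same way for $\tau^*$. If $s_l=s_r$ or $|z-z'|\le2w$, the pair $(\si^*,\tau^*)$ is matched and we take it as $(\hat\si,\hat\tau)$.

Otherwise $z$ and $z'$ are walls. By symmetry we may suppose that $s_l=+$, $s_r=-$ and $\ell:=z'-z>2w$. There are two ways to get a matched pair.

(a) Choose $x$ uniformly among the sites of $(z'-w,z']$ which are good in $\si^*$, and flip $\si^*$ in $(z,x]$, from left to right.

(b) Choose $x'$ uniformly among the sites of $(z,z+w]$ which are good in $\tau^*$, and flip $\tau^*$ in $(x',z']$, from right to left.

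\noindent We claim that the two changes of energy satisfy, for all $x$ and $x'$,
\begin{equation}\label{two}
\Delta H_a(x)+\Delta H_b(x')\le C\ep\log R.
\end{equation}
The flipped intervals have lengths between $\ell/2$ and $\ell$. By \eqref{flip} the left side is, up to $O(1)$, twice
\[
\big\{W_z^\ell(\si^*)+W_{x'}^\ell(\tau^*)\big\}+\big\{W_x^\ell(\si^*)+W_{z'}^\ell(\tau^*)\big\}.
\]
We expand the first bracket by Lemma \ref{parts}. The terms with $u,v\le b$ give at most $C\ep\log R$ by Lemma \ref{wall}(i), and those with only one of $u,v$ larger than $b$ give $O(1)$. The two configurations coincide outside $\La$. They are in the same phase in $(l,z]$ and in opposite phases in $(z,z']$. More precisely, by \eqref{r2}, for $b<u,v\le\ell$,
\[
|m_z^-(u;\si^*)-m_{x'}^-(u;\tau^*)|\le C\ep+\frac{Cw}u,\qquad
|m_z^+(v;\si^*)+m_{x'}^+(v;\tau^*)|\le C\ep+\frac{Cw}v .
\]
The remaining terms therefore cancel up to $C\ep\log R+O(1)$. The second bracket is the same with left and right exchanged, and \eqref{two} is proved.

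It follows that for one of the two moves $\Delta H\le C\ep\log R$ whatever the random choice. We perform that move. Suppose it is (a), and let us count the preimages of a given $(\hat\si,\hat\tau)$. We know $\tau^*=\hat\tau$, hence $z'$, and there are at most $3R$ choices for $z$. In $\hat\si$ the site $x$ is left good with sign $+$ and right good with sign $-$. Two sites with this property cannot be at a distance between $\rho$ and $b$, so there are $O(\rho)$ of them in $(z'-w,z']$. By \eqref{r2} each is chosen with probability at most $2/w$. Since $\ga(\si^*)\le R^{C\ep}\ga(\hat\si)$ and the law of $(\si^*,\tau^*)$ is at most $4\,\ga\otimes\ga$, the bound on the image measure follows.

The move starts from a wall, so \eqref{barrier} holds along it. The proof of \eqref{p1} then gives $\mathbb E[(g(\si^*)-g(\hat\si))^2]\le R^{2+C\eta}\cE$, and likewise for $\tau$. Together with \eqref{p1} this proves \eqref{m1}.
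\end{proof}

\section{Local equilibrium and decay of the free energy}\label{s4}

The main result of this section is the following. It is proved in Subsection \ref{ss41}, and in Subsection \ref{ss42} we deduce Theorem \ref{main}.

\begin{thm}\label{loc}
For any $\ka>0$, all $L$ large enough, all translation invariant $\nu$ and all $1\le R\le L$,
\[
\delta(R)\le L^\ka R^3D+L^{-5}.
\]
\end{thm}

\subsection{Induction on the scale}\label{ss41}
We join two configurations $\si,\tau$ in $\La$ by replacing one with the other from left to right, and we use the encoding argument of Jerrum and Sinclair, \cite{JS}. Given $y$, let $\zeta$ be equal to $\tau$ up to $y$ and to $\si$ after $y$, and let $\zeta'$ be defined with $\si$ and $\tau$ exchanged. The map $(\si,\tau)\mapsto(\zeta,\zeta')$ is a bijection, and for any boundary condition
\begin{equation}\label{swap}
\ga(\si)\ga(\tau)=\ga(\zeta)\ga(\zeta')\exp\big\{\beta W_y^{|\La|}(\si-\tau)\big\}.
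\end{equation}
The exponential is always at most $C|\La|^{4\beta}$. Letting $y$ run through $\La$ and using the Cauchy--Schwarz inequality we get $V_\La\le C|\La|^{1+4\beta}\cE$, hence
\begin{equation}\label{crude}
\delta(R)\le CR^{2+4\beta}D.
\end{equation}
For matched pairs there is a much better bound. We return to the setting of Section \ref{s3}.

\begin{lemma}\label{js}
There are at most $n$ intervals $B_j\subset\La$, of length at most $R^{1-\eta}$, such that for all good $\xi$
\[
\ga\otimes\ga\big[(g(\si)-g(\tau))^2;\ (\si,\tau)\text{ matched}\big]\le nR^{C\ep}\sum_j\ga\big[(g-\ga_{B_j}g)^2\big].
\]
\end{lemma}

\begin{proof}
Divide $\La$ into consecutive segments $Q_1,\dots,Q_J$ of lengths between $10w$ and $20w$. Let $B_j=Q_{j-1}\cup Q_j$, $1\le j\le J+1$, with $Q_0=Q_{J+1}=\emptyset$. For a matched pair, at least half of the sites of $Q_j$ are good in both configurations with the same sign. Choose $y_j$ uniformly among them and let $\zeta_j$ be the configuration $\zeta$ for $y=y_j$. Set $\zeta_0=\si$ and $\zeta_{J+1}=\tau$.

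At $y=y_j$ we have $|m_y^+(u;\si-\tau)|\le2\ep$ for $\rho\le u\le b$. By \eqref{r2} the same quantity is at most $C\ep+Cw/u$ for $u>b$. By Lemma \ref{parts} the exponential in \eqref{swap} is then at most $R^{C\ep}$. Each value of $y_j$ has probability at most $2/|Q_j|$. Summing over it and over $\zeta'$, we find that the image measure of each $\zeta_j$ is at most $R^{C\ep}\ga$.

Since $\zeta_{j-1}$ and $\zeta_j$ coincide outside $B_j$, setting $e_j=g-\ga_{B_j}g$ we have
\[
(g(\si)-g(\tau))^2\le2(J+1)\sum_j\big(e_j(\zeta_{j-1})^2+e_j(\zeta_j)^2\big).
\]
We integrate, and the lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loc}]
We have $V_\La=\frac12\ga\otimes\ga[(g(\si)-g(\tau))^2]$ and $(g(\si)-g(\tau))^2\le f(\si)+f(\tau)$. Hence, for good $\xi$,
\[
V_\La\le\ga[1+f;\ \si\text{ not tame}]+\tfrac12\mathbb E\big[(g(\si)-g(\tau))^2\big].
\]
The first term is estimated by Lemma \ref{reg} and \eqref{p2}, the second by Proposition \ref{match} and Lemma \ref{js}. We integrate over $\xi$, using \eqref{cons} and \eqref{dir}, and get
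\begin{equation}\label{goodbc}
\nu[V_\La;\ \xi\text{ good}]\le n^3R^{C\ep}\delta(R^{1-\eta})+R^{3+C\eta}D+CR^{-A}.
\end{equation}

To remove the condition on $\xi$, consider the $N^2$ intervals $\La=(-2ib,R+2jb]$, $1\le i,j\le N$. By \eqref{grid} and \eqref{transfer}, one of them has a good boundary condition, except on an event of $\nu$-probability at most $4\delta(R^{1-\eta})+R^{-A}$. By \eqref{cons}, $\nu[V_{(0,R]};\,\xi\text{ good}]\le\nu[V_\La;\,\xi\text{ good}]$ for each of them. Recall that $n\le2R^\eta\log R$, $\ep=\eta^2$ and that $A$ is arbitrary. We conclude that there is $p=3+C\eta$ such that, for any $A$ and all large $R$,
\[
\frac{\delta(R)}{R^p}\le\frac{\delta(R^{1-\eta})}{R^{(1-\eta)p}}+D+R^{-A}.
\]
By monotonicity of $\delta$ this also holds when $R$ is not an integer. We take $A=10/\eta$ and iterate until the scale is below $L^\eta$, which takes $O(1)$ steps. There we use \eqref{crude}. The result is $R^{-p}\delta(R)\le O(1)(L^{4\beta\eta}D+L^{-10})$, and the theorem follows by choosing $\eta$ small.
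\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{ss42}
Let $K(R)=\nu\big[\ga_\La[f\log f]\big]$, $|\La|=R$, be the mean conditional relative entropy. The Shannon entropy of the spins in $\La$ given all the others is at most their entropy given those on the left, which is $R$ times the entropy density of $\nu$. The interaction of each translate of $\La$ with its complement is at most $C\log(2R)$. Hence, by \eqref{rn},
\begin{equation}\label{hK}
h(\nu)\le\frac{K(R)+C\log(2R)}R .
\end{equation}

\begin{lemma}\label{bis}
If $2R\le L$, then $K(2R)-2K(R)\le C\delta(2R)\log L+L^{-1}$.
\end{lemma}

\begin{proof}
Let $\La$ have halves $B,B'$ of length $R$. Fix $\xi$ and write $\ga=\ga_\La(\cdot|\xi)$, $p=\ga_Bf$, $q=\ga_{B'}f$. Then $K(2R)-2K(R)$ is the mean over $\xi$ of $\ga[f\log(pq/f)]$.

Let $v=\ga[(g-1)^2]$, so that $v\le2V_\La$. By convexity $\ga[(\sqrt p-1)^2]\le v$, and likewise for $q$. The complement of $E=\{p\le2,\ q\le2\}$ thus has probability at most $Cv$. Since $s\le2+2(\sqrt s-1)^2$, the integrals of $f,p,q$ over $E^c$ are also at most $Cv$. On $E$ we use
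\[
f\log(pq/f)\le pq-f=(p-1)(q-1)+(p+q-1-f).
\]
The first term has integral at most $Cv$ over $E$. So has the second, because its total integral is zero.

On $E^c$ we use $f\log(pq/f)\le f\log T+pq/T$, where $T\ge1$. The measure $\ga$ is at most $CR^{4\beta}$ times the product of its marginals on $B$ and $B'$, so that $\ga[pq]\le CR^{4\beta}$. The choice $T=CR^{4\beta}L$ proves the lemma.
\end{proof}

On a single site $f$ is bounded, so $K(1)\le CD$. Let $L$ be a large power of $2$. We sum Lemma \ref{bis} over dyadic $R$ and use \eqref{hK} and Theorem \ref{loc}:
\[
h(\nu)\le C\big(L^{2+\ka}D+L^{-1}\big)\log L.
\]
We take $L$ of order $D^{-1/3}$ when $D$ is small, and recall that $h\le C$ in any case. We obtain, for every $\ka>0$ and every translation invariant $\nu$,
\begin{equation}\label{nash}
h(\nu)^{3+\ka}\le O(1)\,D(\nu).
\end{equation}
By \eqref{diss}, $h(\nu_t)$ is nonincreasing and $h(\nu_{2t})^{3+\ka}\le O(1)\,h(\nu_t)/t$. Induction over dyadic times gives $h(\nu_t)\le O(1)\,t^{-1/(2+\ka)}$. This proves \eqref{decay} and Theorem \ref{main}. \qed

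\section{Lifetime of domains}\label{s5}

Here we prove Theorem \ref{sharp}. As in \cite{KO}, we bound the distance covered by the system in terms of the dissipation. For a sharp exponent we need an observable which follows the large scale walls and ignores the thermal fluctuations.

Let $\ep=m/100$ and let $a$ be given by Proposition \ref{eq} for $\ep/2$. Call $s(I)$ the sign of $\bs(I)$, and $s_t(I)$ its value at time $t$. If $I,I'$ have length at least $\ell$ and lie in an interval of length $\lambda\ell$, then
\begin{equation}\label{signs}
\nu\big(s(I)\ne s(I')\big)\le C\lambda\big(\ell h(\nu)+\ell^{-a}\big).
\end{equation}
Indeed, cover the large interval by consecutive cells of length $\lfloor\ep\ell\rfloor$. If all the cells and all the unions of two adjacent cells are $\ep$-pure, the cells have a common sign, which is also that of $I$ and $I'$. Thus \eqref{signs} follows from \eqref{pure}.

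\begin{prop}\label{life}
For any $\ka>0$ there is $\ka'>0$ such that for all translation invariant $\nu_0$, all $T>0$ and all intervals $I$ of length $\ell$,
\[
\mathbb P\big(s_T(I)\ne s_0(I)\big)\le O(1)\Big(\ell^\ka\big(T\ell^{-2}+\ell h(\nu_0)\big)^{1/2}+\ell^{-\ka'}\Big).
\]
\end{prop}

\begin{proof}
We may suppose that $\ell$ is large and $\ell h(\nu_0)\le1$.

\emph{The observable.} Let $j_0=\lceil2/a\rceil$, take an integer $k>j_0$ with $(j_0+1)/k\le\ka$, and set $\ell_j=\lceil\ell^{j/k}\rceil$. Let $\psi(s)=\max(-1,\min(1,2s))$. Starting from $u_{j_0-1}(y)=\si_y/m$, define for $j_0\le j\le k$
\[
z_j(y)=\frac1{\ell_j}\sum_{y<y'\le y+\ell_j}u_{j-1}(y'),\qquad u_j(y)=\psi(z_j(y)).
\]
Then $u_j(y)$ depends on the spins in $(y,y+2\ell_j]$, $\ \sum_y|\nabla_xu_j(y)|=O(1)$ and $\nabla_xz_j(y)=O(1/\ell_j)$. Call $y$ \emph{$j$-bad} if $(y,y+\ell_j]$ is not $\ep$-pure, and \emph{$j$-faithful} if $z_j(y)$ is within $1/10$ of $m_y^+(\ell_j)/m$. All sites are $j_0$-faithful. We have the following two facts.

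\smallskip
{\bf F.1} If $y$ is $j$-faithful and not $j$-bad, then $u_j(y)=s((y,y+\ell_j])$ and $\nabla_xu_j(y)=0$ for all $x$.

\smallskip
{\bf F.2} If all but a fraction $\ep$ of the sites of $(y,y+\ell_{j+1}]$ are $j$-faithful and not $j$-bad, then $y$ is $(j+1)$-faithful.

\smallskip\noindent The first holds because $|z_j(y)|>0.8$, and the second follows from the first by averaging. Let $U_t$ be the mean of $u_k$ over $I$ at time $t$. By F.1, F.2, Markov's inequality, \eqref{pure} and \eqref{signs}, for all $t\ge0$
\begin{equation}\label{U}
\mathbb E|U_t-s_t(I)|\le O(1)\big(\ell h(\nu_0)+\ell_{j_0}^{-a}\big).
\end{equation}

\emph{Pivotal sites.} Call $x$ pivotal if $\nabla_xu_k(y)\ne0$ for some $y$. We claim that for translation invariant $\nu$
\begin{equation}\label{piv}
\nu(0\text{ is pivotal})\le O(1)\,\ell^{2\ka}\big(\ell^{-1}+\ell^2D(\nu)\big).
\end{equation}
Let $M'$ be a large constant. For $j_0\le j\le k$ let $E_j(x)$ be the following event: for each $j_0\le i<j$ and each interval of length $3\ell_{i+1}$ in $[x-9\ell_j,x+9\ell_j]$, the $i$-bad sites of that interval can be covered by $M'$ intervals of length $2\ell_i$. These events decrease with $j$, and $E_{j_0}(x)$ always holds.

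If such a cover does not exist, there are $M'$ $i$-bad sites at mutual distances at least $2\ell_i$. Rounding them to a grid of mesh $\lfloor\ep\ell_i/4\rfloor$ we get $M'$ disjoint intervals of length $\ell_i$ which are not $\ep/2$-pure, chosen among $O(\ell^{1/k})$. Since $\ell_i^{a}\ge\ell^{2/k}$, Proposition \ref{eq}, \eqref{rn} and \eqref{transfer} give, for $M'$ large and any interval $Q$ of length $\ell_j$,
\begin{equation}\label{fail}
\nu\big(E_{j+1}(x)\text{ fails for some }x\in Q\big)\le\ell^{-5}+2\delta(30\ell_{j+1}).
\end{equation}

Let $X_j$ be the set of the pivotal $x\in Q$ for which $E_j(x)$ holds, and let $x\in X_j$. For each $j_0\le i<j$ there is $y\in[x-2\ell_i,x)$ with $\nabla_xu_i(y)\ne0$. This $y$ is $i$-faithful by repeated use of F.2, so it is $i$-bad by F.1. It follows that the part of $X_j$ in any interval of length $\ell_{i+1}$ can be covered by $4M'$ intervals of length $\ell_i$. Hence $|X_j|\le(4M')^k\ell_{j_0}$. We decompose according to the last $j$ for which $E_j(0)$ holds, and average over translations by $Q$. By \eqref{fail},
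\[
\nu(0\text{ is pivotal})\le O(\ell_{j_0})\Big(\frac1\ell+\sum_{j_0\le j<k}\frac{\ell^{-5}+\delta(30\ell_{j+1})}{\ell_j}\Big),
\]
and \eqref{piv} follows from Theorem \ref{loc} with $L=30\ell$.

\emph{Conclusion.} Let $\La$ be the union of consecutive translates $I_1,\dots,I_q$ of $I$. We condition on the initial signs $s_0(I_1),\dots,s_0(I_q)$. On average this increases the initial relative entropy in $\La$ by at most $q\log2$. To each conditioned process we apply \eqref{bal1} and \eqref{bal2}, with
\[
G=\sum_{i\le q-2}s_0(I_i)\sum_{y\in I_i}u_k(y).
\]
Here $\nabla_xG$ is $O(1)$, and it vanishes unless $x$ is pivotal. We integrate in time, average over the conditioning by the Cauchy--Schwarz inequality, divide by $q\ell$ and let $q\to\infty$. This gives
\[
\big|\mathbb E[s_0(I)(U_T-U_0)]\big|\le O(1)\big(h(\nu_0)+\ell^{-1}\big)^{1/2}\Big(\int_0^T\nu_t(0\text{ is pivotal})\,dt\Big)^{1/2}.
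\]
By \eqref{piv} and \eqref{diss} the right side is at most $O(1)\,\ell^\ka(T\ell^{-2}+\ell h(\nu_0))^{1/2}$. Since $2\mathbb P(s_T\ne s_0)=\mathbb E[s_0(s_0-s_T)]$, the proposition follows from \eqref{U}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The upper bounds are given by Theorem \ref{main}.

(i) Suppose that $h(\nu_t)\le t^{-1/2-3\alpha}$ for some $0<\alpha<1/2$ and all large $t$. For dyadic $T$ let $I_T=(0,\lceil T^{1/2+\alpha}\rceil]$. We apply Proposition \ref{life} with initial law $\nu_T$ and $\ka=\alpha/2$, and then \eqref{signs} at time $2T$. It follows that $\mathbb P(s_T(I_T)\ne s_{2T}(I_{2T}))$ is bounded by a negative power of $T$. By \eqref{pure}, so is the probability that $I_T$ is not $\ep$-pure at time $T$.

By the Borel--Cantelli lemma $s_T(I_T)$ has almost surely a limit $s_\infty=\pm1$, and $I_T$ is eventually pure. Hence $s_\infty$ is invariant under translations and odd under the global spin flip. The trajectory is a translation covariant function of the initial configuration and of independent clocks and coins at the sites, so its law is ergodic. Then $s_\infty$ is constant, which contradicts the symmetry.

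(ii) Let $0<\alpha<\min(a,1/2)$, $\ell=\lceil T^{1/2+\alpha}\rceil$ and $\ell'=\lceil\ell^{1+\alpha}\rceil$. Let $\nu_0$ be the product of the free Gibbs measures on consecutive blocks of length $\ell'$, averaged over translations. Then $h(\nu_0)\le C\log\ell'/\ell'$. Two intervals of length $\ell$ at distance $\ell'$ have opposite signs at time $0$ with probability $1/2-o(1)$. By Proposition \ref{life} with $\ka=\alpha/4$, the same holds at time $T$. By \eqref{signs}, $h(\nu_T)\ge c/\ell'$ for $T$ large. Since $\alpha$ is arbitrarily small, the theorem is proved.
\end{proof}

\appendix

\section{}\label{aA}

In this appendix we prove Lemma \ref{bal}. The marginal in $\La$ evolves with the rates $\bar c_x=\nu_t[c_x|\si_\La]$, and $f_t>0$ for $t>0$. Let $c_x^\La$ be the heat bath rates of $\mu_\La$. They are bounded below and reversible for $\mu_\La$. Moreover $|\bar c_x-c_x^\La|\le C/\mathrm{dist}(x,\La^c)$, and these errors add up to at most $C\log|\La|$. Since $\log s\le2(\sqrt s-1)$,
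\[
\frac{dS_t}{dt}=\sum_x\mu_\La[\bar c_xf_t\nabla_x\log f_t]\le2\sum_x\mu_\La\big[\bar c_x\sqrt{f_t}\,\nabla_x\sqrt{f_t}\big].
\]
With $c_x^\La$ in place of $\bar c_x$ the right side equals $-\sum_x\mu_\La[c_x^\La(\nabla_x\sqrt{f_t})^2]$. As $\mu_\La[\sqrt{f_t}\,|\nabla_x\sqrt{f_t}|]\le C$, \eqref{bal1} follows.

Up to the same errors, $\frac d{dt}\nu_t[G]$ equals $-\frac12\sum_x\mu_\La[c_x^\La\nabla_xf_t\,\nabla_xG]$. We factor $\nabla_xf_t$ as a difference of squares, and \eqref{bal2} follows from the Cauchy--Schwarz inequality and from $\mu_\La(\si^x)\le C\mu_\La(\si)$.

Finally, the term $x$ of $\mathcal D_t$ equals $\nu_t\big[(\sqrt{p/q}-\sqrt{(1-p)/(1-q)})^2\big]$. Here $p$ and $q$ are the probabilities that $\si_x=1$, given the other spins in $\La$, under $\nu_t$ and $\mu_\La$. When $\nu_t$ is translation invariant and $\mathrm{dist}(x,\La^c)\to\infty$, by martingale convergence this term has a limit not smaller than $D(\nu_t)$. We integrate \eqref{bal1}, divide by $|\La|$ and use Fatou's lemma to get \eqref{diss}. \qed

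\section{}\label{aB}

We begin the proof of Proposition \ref{eq} with two lemmas. Let $\phi_\La$ be the free random cluster measure in $\La$, with cluster weight $2$ and edge parameters $1-\exp(-2\beta|x-y|^{-2})$. The measure $\mu_\La$ is obtained from it by giving independent signs to the clusters. Given all the other edges, the law of the edges inside a subinterval $I$ dominates $\phi_I$; see \cite{Gr}. We use three known facts.
\begin{itemize}
\item The free and wired infinite volume measures coincide, \cite[Corollary 3]{Ra}. Hence the origin percolates with probability $m$ under the free one.
\item The infinite cluster is unique, \cite{GKN}.
\item The interaction \eqref{ham} is reflection positive for reflections between sites, \cite{FILS}.
\end{itemize}
In the remaining appendices $c$ may depend on $\ep$, which we suppose small compared with $m$.

\begin{lemma}\label{upper}
For any $\ep>0$ there are $c>0$, $K_*$ and $n_0$ with the following property. Let $U\subset\La$ be a union of disjoint intervals of length at least $n_0$. Let $N_U$ be the number of sites of $U$ whose cluster has at least $K_*$ sites in $U$. Then
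\[
\mu_\La\big(|\bs(U)|>m+\ep\big)\le2e^{-c|U|},\qquad\phi_\La\big(N_U>(m+\ep)|U|\big)\le e^{-c|U|}.
\]
\end{lemma}

\begin{proof}
For $n_0$ large and then $\lambda>0$ small, any interval $Q$ with $n_0\le|Q|\le2n_0$ satisfies $\ga_Q[e^{\lambda|Q|\bs(Q)}|+]\le e^{\lambda(m+\ep/2)|Q|}$. We divide $U$ into such intervals. By monotonicity in the boundary condition, $\mu_\La[e^{\lambda|U|\bs(U)}]\le e^{\lambda(m+\ep/2)|U|}$. The left side equals $\phi_\La[\prod_{\mathcal C}\cosh(\lambda|\mathcal C\cap U|)]$, the product being over clusters, so it is at least $\phi_\La[e^{(\lambda-K_*^{-1}\log2)N_U}]$. Both bounds follow from Chebyshev's inequality, for $K_*$ large.
\end{proof}

A statement similar to the next one is a step in Bhattacharya's work on the critical jump, \cite{Bh}. We give a direct proof for $\beta>\beta_c$.

\begin{lemma}\label{base}
For any $\ep>0$ there are arbitrarily long intervals $\La$, of even length, such that $\mu_\La(|\bs(\La)|<m-\ep)\le\ep$.
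\end{lemma}

\begin{proof}
Let $Z_n$ be the free partition function of $n$ sites, $P=\lim n^{-1}\log Z_n$ and $F_n=\log Z_n-nP$. Then $|F_n|\le C\log(2n)$. Fix integers $q\ge4/\ep$ and $k$. Among the numbers $n=2^kq^i$ there are infinitely many with $F_{2n}-F_{2qn}\le C\log q$, and we let $n\to\infty$ along them. Let $\La$ consist of an interval $X$ of length $2(q-1)n$ with an interval of length $n$ on each side.

For $1\le j\le k$ divide $X$ into $2^j$ equal blocks, and let $\mathcal B_j$ consist of these blocks and of the unions of two adjacent ones. Set
\[
Y=\sum_{j=1}^k\sum_{B\in\mathcal B_j}\big(m^2-\bs(B)^2\big).
\]
The weight $e^{\lambda Y}$ lowers the coupling $\beta d^{-2}$ at distance $d$ to a value which is at least
\[
J_n(d)=\beta d^{-2}-C\lambda\max(d,2^{-k}|X|)^{-2}.
\]
We fix $\lambda>0$, depending only on $\beta$, so that $\beta-C\lambda>\beta_c$.

The spontaneous magnetization $m_n$ for the couplings $J_n$ tends to $m$. Indeed the free infinite volume random cluster measures increase to the one for $\beta d^{-2}$, so they can be realized as configurations $\omega_n\uparrow\omega$. Each $\omega_n$ has an infinite cluster, and that of $\omega$ is unique. A site of the latter is joined by a finite path to an infinite cluster of the first $\omega_n$, so it percolates in $\omega_n$ for $n$ large.

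Let $z_j$ be the free partition function of $j$ consecutive copies of $X$, each with the weight $e^{\lambda Y}$, and an interval of length $n$ on each side. Since $Y$ is symmetric, reflection at the left end of the first copy gives $z_j^2\le z_0z_{2j}$. Therefore
\[
\log(z_1/z_0)\le\lim_jj^{-1}\log z_j\le|X|P+\lambda\langle Y\rangle.
\]
The last step is Jensen's inequality, and $\langle\cdot\rangle$ is the plus state of the periodically perturbed ferromagnet. By Griffiths' inequality $\langle\bs(B)^2\rangle\ge m_n^2$, so $\lambda\langle Y\rangle\le1$ for $n$ large. As $z_0=Z_{2n}$ and $z_1=Z_{2qn}\mu_\La[e^{\lambda Y}]$, we get
\begin{equation}\label{expY}
\mu_\La[e^{\lambda Y}]\le e^{F_{2n}-F_{2qn}+1}\le e\,q^C .
\end{equation}

By Lemma \ref{upper}, with probability tending to one $|\bs(B)|\le m+o(1)$ for all the $B$ above. Suppose in addition that $|\bs(\La)|<m-\ep$, so that $|\bs(X)|<m-\ep/2$. Then each $\mathcal B_j$ contains a set with $|\bs(B)|<m-\ep/2$. Otherwise its blocks would all have the same sign and we would have $|\bs(X)|\ge m-\ep/2$. Thus $Y\ge km\ep/2-o(1)$. By \eqref{expY} this has probability less than $\ep/2$, if $k$ was chosen large.
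\end{proof}

\section{}\label{aC}

Let $p(n,u)$ be the probability under $\phi_{(0,n]}$ that no cluster has at least $un$ sites. If $\mathcal C_*$ is the largest cluster in $\La$, then
\[
\mu_\La[\bs(\La)^2]=|\La|^{-2}\phi_\La\Big[\sum_{\mathcal C}|\mathcal C|^2\Big]\le|\La|^{-2}\phi_\La\big[|\mathcal C_*|N_\La\big]+K_*/|\La| ,
\]
and $|\mathcal C_*|\le\max(N_\La,K_*)$. Hence, by Lemmas \ref{upper} and \ref{base},
\begin{equation}\label{liminf}
\liminf_{n\to\infty,\ n\text{ even}}p(n,u)=0\qquad\text{for all }u<m.
\end{equation}
We improve this by the renormalization of Duminil-Copin, Garban and Tassion, \cite{DGT}. Their argument is for densities above $3/4$, and Lemma \ref{upper} replaces that assumption.

\begin{lemma}\label{giant}
For any $u<m$ there is $a>0$ such that $p(n,u)\le n^{-a}$ for all large $n$.
\end{lemma}

\begin{proof}
By \eqref{theta} we can fix $u_*\in(0.9m,m)$, $u_*>u$, with $\alpha:=\min(1,\beta u_*^2-1/2)>0$. Let $v\ge u_*$, let $n$ be even and large, and write $p=p(n,v)$. We claim that for $L\ge n$ and for $K$ large
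\begin{align}
p\big(L,v(1-n/L)\big)&\le(2L/n)(p+e^{-cn}),\label{c1}\\
p\big(Kn,v-2K^{-1/2}\big)&\le CK^{-\alpha}p+4K^2p^2+2Ke^{-cn}.\label{c2}
\end{align}

In $(0,Kn]$ consider the blocks $B_i=((i-1)n/2,(i+1)n/2]$, $1\le i<2K$. A \emph{giant} of $B_i$ is a cluster of the configuration restricted to $B_i$ with at least $vn$ sites. Outside an event of probability $2Ke^{-cn}$, each half block $U$ has $N_U\le1.1m|U|$. A giant then has at least $0.7m|U|$ sites in each half of its block, so the giants of consecutive blocks intersect. This proves \eqref{c1}, with $K=\lfloor L/n\rfloor$.

The probability that two disjoint blocks have no giant is at most $4K^2p^2$. It remains to consider the case when $B_i$ has no giant, while all the blocks other than $B_i,B_{i+1}$ have one. We may suppose that the giants of the $B_j$ with $j\le i-2$ form a connected set $\mathcal C_-$, and those with $j\ge i+2$ a connected set $\mathcal C_+$. Together they have at least $vn(K-2)$ sites. Let $q$ be the largest integer such that $B_{i-2q}$ and $B_{i+2q}$ both exist. If $q\le\sqrt K$, one of $\mathcal C_\pm$ is already large enough.

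If $q>\sqrt K$, it suffices that an edge between $\mathcal C_-$ and $\mathcal C_+$ be open. These edges lie in no block. Given all the other edges, the probability that they are all closed is at most
\[
2\exp\Big\{-2\beta\sum_{x\in\mathcal C_-,\,y\in\mathcal C_+}|x-y|^{-2}\Big\}\le2\exp\Big\{-2\beta v^2\sum_{j,j'=1}^q(j+j'+1)^{-2}\Big\}\le Cq^{-2\beta u_*^2}.
\]
The factor $2$ appears once because opening these edges changes the number of clusters by at most one. Summing over $i$ we get \eqref{c2}.

Now let $v_0\in(u_*,m)$ and define
\[
K_{i+1}=\lceil K_i^{1+\alpha/5}\rceil,\qquad n_{i+1}=K_in_i,\qquad v_{i+1}=v_i-2K_i^{-1/2}.
\]
We take $K_0$ large, so that all $v_i\ge u_*$. By \eqref{liminf} we can then take $n_0$ even and as large as we wish with $p(n_0,v_0)\le K_0^{-4}$. By \eqref{c2} and induction, $p(n_i,v_i)\le K_i^{-4}$ for all $i$. If $n_{i+1}\le L<n_{i+2}$ and $i$ is large, \eqref{c1} with $n=n_i$ gives $p(L,u)\le K_i^{-1}$. Since $L\le n_0K_0\cdots K_{i+1}$ is bounded by a fixed power of $K_i$, the lemma is proved.
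\end{proof}

\begin{proof}[Proof of Proposition \ref{eq}]
We decompose according to the set $\mathcal S$ of those $j$ for which the configuration restricted to $I_j$ has a cluster with at least $(m-\ep/4)|I_j|$ sites. A given value of $\mathcal S$ has probability at most $\prod_{j\notin\mathcal S}p_j$, where $p_j=p(|I_j|,m-\ep/4)$.

Let $U$ be the union of the $I_j$, $j\in\mathcal S$. Call a cluster large if it has at least $K_*$ sites in $U$, with $K_*$ given by Lemma \ref{upper} for $\ep/4$. For $j\in\mathcal S$ let $N_j$ be the number of sites of $I_j$ in large clusters, and $X_j$ the sum of the other spins of $I_j$. At least $(m-\ep/4)|I_j|$ of these $N_j$ sites have the same spin, so
\[
|I_j|\,\big||\bs(I_j)|-m\big|\le N_j-m|I_j|+\ep|I_j|/2+|X_j|.
\]
If no $I_j$ is $\ep$-pure and $\mathcal S\neq\emptyset$, then either $N_U>(m+\ep/4)|U|$ or $\sum_{j\in\mathcal S}|X_j|>\ep|U|/4$. The first event is estimated by Lemma \ref{upper}. Given the clusters, each sum $\sum_j\pm X_j$ is a combination of independent signs, and the squares of its coefficients add up to at most $K_*|U|$. By Hoeffding's inequality the union of the two events has probability at most $\prod_{j\in\mathcal S}4e^{-c|I_j|}$.

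We take the geometric mean of the two bounds and sum over $\mathcal S$. The result is $\prod_j\big(p_j^{1/2}+2e^{-c|I_j|/2}\big)$, and the proposition follows from Lemma \ref{giant}.
\end{proof}

\begin{thebibliography}{ACCN}
\bibitem[ACCN]{ACCN} M. Aizenman, J.T. Chayes, L. Chayes, C.M. Newman, \emph{Discontinuity of the magnetization in one-dimensional $1/|x-y|^2$ Ising and Potts models}, J. Stat. Phys. 50 (1988).
\bibitem[AC]{AC} S.M. Allen, J.W. Cahn, \emph{A microscopic theory for antiphase boundary motion and its application to antiphase domain coarsening}, Acta Metall. 27 (1979).
\bibitem[Bh]{Bh} D. Bhattacharya, \emph{Universal critical jump for inverse-square Ising ferromagnets}, arXiv:2610.36131.
\bibitem[Br]{Bray} A.J. Bray, \emph{Theory of phase-ordering kinetics}, Adv. Phys. 43 (1994).
\bibitem[BR]{BR} A.J. Bray, A.D. Rutenberg, \emph{Growth laws for phase ordering}, Phys. Rev. E 49 (1994).
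\bibitem[CFMP]{CFMP} M. Cassandro, P.A. Ferrari, I. Merola, E. Presutti, \emph{Geometry of contours and Peierls estimates in $d=1$ Ising models with long range interactions}, J. Math. Phys. 46 (2005).
\bibitem[CLP]{CLP} F. Corberi, E. Lippiello, P. Politi, \emph{One dimensional phase-ordering in the Ising model with space decaying interactions}, J. Stat. Phys. 176 (2019).
\bibitem[DGT]{DGT} H. Duminil-Copin, C. Garban, V. Tassion, \emph{Long-range models in 1D revisited}, arXiv:2011.04642.
\bibitem[FILS]{FILS} J. Fr\"ohlich, R. Israel, E.H. Lieb, B. Simon, \emph{Phase transitions and reflection positivity. I}, Comm. Math. Phys. 62 (1978).
\bibitem[FS]{FS} J. Fr\"ohlich, T. Spencer, \emph{The phase transition in the one-dimensional Ising model with $1/r^2$ interaction energy}, Comm. Math. Phys. 84 (1982).
\bibitem[GKN]{GKN} A. Gandolfi, M.S. Keane, C.M. Newman, \emph{Uniqueness of the infinite component in a random graph with applications to percolation and spin glasses}, Probab. Theory Related Fields 92 (1992).
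\bibitem[GG]{GG} S. Ganguly, R. Gheissari, \emph{Polynomial mixing for 2D Ising with plus boundary conditions}, arXiv:2611.31180.
\bibitem[GS]{GS} R. Gheissari, A. Sly, \emph{Rapid phase ordering of Ising dynamics on $\mathbb Z^2$}, arXiv:2605.08052.
\bibitem[Gl]{Gl} R.J. Glauber, \emph{Time-dependent statistics of the Ising model}, J. Math. Phys. 4 (1963).
\bibitem[Gr]{Gr} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.
\bibitem[Ho]{Ho} R. Holley, \emph{Free energy in a Markovian model of a lattice spin system}, Comm. Math. Phys. 23 (1971).
\bibitem[IN]{IN} J.Z. Imbrie, C.M. Newman, \emph{An intermediate phase with slow decay of correlations in one dimensional $1/|x-y|^2$ percolation, Ising and Potts models}, Comm. Math. Phys. 118 (1988).
\bibitem[JS]{JS} M. Jerrum, A. Sinclair, \emph{Approximating the permanent}, SIAM J. Comput. 18 (1989).
\bibitem[KO]{KO} R.V. Kohn, F. Otto, \emph{Upper bounds on coarsening rates}, Comm. Math. Phys. 229 (2002).
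\bibitem[LC]{LC} B.P. Lee, J.L. Cardy, \emph{Phase ordering in one-dimensional systems with long-range interactions}, Phys. Rev. E 48 (1993).
\bibitem[Lif]{Lif} I.M. Lifshitz, \emph{Kinetics of ordering during second-order phase transitions}, Sov. Phys. JETP 15 (1962).
\bibitem[Lig]{Li} T.M. Liggett, \emph{Interacting Particle Systems}, Springer, 1985.
\bibitem[Ra]{Ra} A. Raoufi, \emph{Translation-invariant Gibbs states of the Ising model: general setting}, Ann. Probab. 48 (2020); arXiv:1710.07608.
\bibitem[RB]{RB} A.D. Rutenberg, A.J. Bray, \emph{Phase-ordering kinetics of one-dimensional nonconserved scalar systems}, Phys. Rev. E 50 (1994).
\end{thebibliography}

\end{document}
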